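\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The phase boundary of the planar $\pm J$ Ising model near the Onsager point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider the Ising model on $\Z^2$ in which each bond is made antiferromagnetic independently with a small probability $p$. We prove that ferromagnetic order sets in at inverse temperature $\beta_c+\sqrt2\,p+O(p^\alpha)$, for every $\alpha<16/15$. This is the slope predicted by Domany in 1979. On the ordered side, the spontaneous magnetization is asymptotic to the Onsager--Yang magnetization at $\beta-\sqrt2\,p$, uniformly down to zero temperature. On the other side, spin correlations decay exponentially. The same proof gives Harris's slope for the bond-diluted model. In dimension $d\ge3$ we show that order survives a small density of antiferromagnetic bonds at every temperature below the critical one.
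\end{abstract}
\maketitle

\section{Introduction}

In this article we locate the ferromagnetic transition of the Ising model with a small quenched density of impurity bonds, which may be antiferromagnetic.

We work on $\Z^d$, $d\ge2$, with the sup norm. Let $\La_n(x)$ be the box of radius $n$ around $x$, and $\La_n=\La_n(0)$. For a finite $D\subset\Z^d$, let $E(D)$ be the set of edges with at least one endpoint in $D$. We write $\sigma_e=\sigma_x\sigma_y$ for $e=\{x,y\}$, and $M_D=\sum_{x\in D}\sigma_x$. Given real couplings $K=(K_e)$ and a boundary condition $\tau\in\{-1,1\}^{\Z^d}$, the Ising measure is
\[
\mu^\tau_{D,K}(\sigma)=\frac1{Z^\tau_{D,K}}\exp\Big(\sum_{e\in E(D)}K_e\sigma_e\Big),\qquad \sigma=\tau\text{ outside }D.
\]

Fix $a\in[-1,1)$. Let the $J_e$ be independent, equal to $a$ with probability $p$ and to $1$ otherwise, and let $\E$ be the average over $J$. The choice $a=-1$ is the $\pm J$ model, and $a=0$ is the bond-diluted model. The \emph{spontaneous magnetization} is
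\[
m(\beta,p)=\psi'(0+),\qquad \psi(h)=\lim_{n\to\infty}\frac1{|\La_n|}\,\E\log\mu^\tau_{\La_n,\beta J}\big[e^{hM_{\La_n}}\big].
\]
It is classical that this limit exists, is convex, and does not depend on $\tau$. We denote by $m^*(\beta)=m(\beta,0)$ and $\beta_c$ the magnetization and the critical point of the pure model. For $d=2$ one has $\beta_c=\frac12\log(1+\sqrt2)$ and $m^*(\beta)=(1-\sinh^{-4}2\beta)^{1/8}$ for $\beta>\beta_c$ \cite{Ons,Yang}. Set
\[
\lambda=\frac1{\coth((1-a)\beta_c)-1/\sqrt2}\qquad(d=2).
\]

\begin{main}\label{T1}
Let $d=2$ and $1<\alpha<16/15$.
\begin{enumerate}
\item As $p\to0$,
\[
\sup_{\beta\ge\beta_c+\lambda p+p^\alpha}\Big|\frac{m(\beta,p)}{m^*(\beta-\lambda p)}-1\Big|\longrightarrow0 .
\]
\item If $p$ is small enough and $0\le\beta\le\beta_c+\lambda p-p^\alpha$, then $m(\beta,p)=0$. Moreover, there are $c,C>0$, depending on $\beta$ and $p$, such that
\[
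\E\big|\mu^\tau_{\La_n,\beta J}[\sigma_x]\big|+\E\big|\mu^\tau_{\La_n,\beta J}[\sigma_x\sigma_y]\big|\le Ce^{-cr}
\]
whenever $\tau$ is deterministic, $\La_r(x)\subset\La_n$ and $y\notin\La_r(x)$.
\end{enumerate}
\end{main}

So both $\inf\{\beta:m(\beta,p)>0\}$ and $\sup\{\beta:m(\beta,p)=0\}$ equal $\beta_c+\lambda p+O(p^\alpha)$. For $a=-1$ we have $\lambda=\sqrt2$. In terms of the critical temperature, this reads
\begin{equation}\label{Domany}
\frac{T_c'(0)}{T_c(0)}=-\frac{2\sqrt2}{\log(1+\sqrt2)}=-3.209\ldots,
\end{equation}
which is the value obtained by Domany \cite{Dom} through a replica expansion. For $a=0$ we have $\lambda=2-\sqrt2$, and we get Harris's value $-1.329\ldots$ \cite{Har}. A part of the argument does not use planarity, and it gives the continuity of the phase boundary at $p=0$ in every dimension.

\begin{main}\label{T2}
Let $d\ge3$ and $\beta>\beta_c$. Then $m(\beta,p)\to m^*(\beta)$ as $p\to0$.
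\end{main}

For $a<0$ the FKG inequality and the monotonicity in the couplings fail. Moreover, a negative bond is rare but is not weak. We deal with this by averaging the Gibbs measure over $J$. The average is the pure model at $b=\beta-\lambda p$, reweighted by $e^f$, where $f$ is a non-local function of the variables $\sigma_e$. Our key estimate is that, for $\beta-\beta_c=O(p)$, each variable changes $f$ by only $O(p^2\log(1/p))$. Locally, such a perturbation does no more than a magnetic field of the same size. At the correlation length, this field is negligible as soon as it is much smaller than $|b-\beta_c|^{15/8}$, whence the exponent $16/15$. We then pass to larger scales by two separate coarse-graining arguments. Throughout, the substitute for monotonicity is that an Ising model with signed couplings is a ferromagnetic random-cluster model conditioned on a decreasing topological event \cite{New97,Lupu}.

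Let us describe what was known. For $a<0$, ferromagnetic order was proved at low temperature by contour arguments \cite{HM,CCF}. Regions without order come from the comparison with the pure model and from Nishimori's gauge inequality \cite{Nis}. As far as we know, it had not been proved in any dimension that order persists for small $p$ at every $\beta>\beta_c$. The corresponding statement for a weak random field in $d\ge3$ is due to Ding, Liu and Xia \cite{DLX}, who also combine coarse graining with a Peierls argument. For $a\ge0$, comparison inequalities bound the shift of the critical point linearly in $p$ \cite{ACCN}, but we know of no earlier proof of the exact slope. Formula \eqref{Domany} was tested numerically in \cite{OTKBM}, with the result $-3.214(17)$. The recent universality results \cite{OAI} treat weak ferromagnetic disorder and weak deterministic interactions, and so do not cover the $\pm J$ model. The recent results of Pei \cite{Pei} on the ferromagnetic boundary concern mean-field models and a decorated lattice below the Nishimori temperature.

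The plan of the paper is the following. Section \ref{S2} recalls the random-cluster representation and the facts that we need on the pure model. In Section \ref{S3} we prove the key estimate on the averaged measure. Section \ref{S4} controls the local effect of the weight $e^f$. In Section \ref{S5} we prove Theorem \ref{T1}(1) and Theorem \ref{T2}, and in Section \ref{S6} we prove Theorem \ref{T1}(2). Section \ref{S7} discusses what the results give and what they leave open.

\section{Preliminaries}\label{S2}

Unless stated otherwise, constants $c,C$ depend only on $d$, $a$ and $\alpha$. For ferromagnets we use freely the FKG and Griffiths inequalities, the Markov property and the comparison between boundary conditions; see \cite{Gri}.

\subsection{Signed couplings and topological conditioning}

For $K\ge0$, the FK measure $\phi^\xi_{D,K}$ gives a configuration $\omega\subset E(D)$ of open edges the weight $2^{k(\omega)}\prod_{e\in\omega}(e^{2K_e}-1)$. Here $k(\omega)$ counts the clusters after the boundary vertices are identified according to the partition $\xi$. In the wired case $\xi=1$, all of $D^c$ becomes a single vertex $\partial$. We write $\phi_b$ and $\mu^+_b$ for the wired and plus measures in infinite volume with $K\equiv b$.

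Now let $K$ be real and let $\tau$ be a boundary condition. Give $e=\{x,y\}\in E(D)$ the sign of $K_e$, multiplied by $\tau_y$ if $y\notin D$. The \emph{holonomy} of a cycle in the wired graph is the product of its signs. Let $\mathcal T$ be the event that no open cycle has holonomy $-1$. Given spins $\sigma$, the \emph{associated FK configuration} is obtained by opening each edge with $K_e\sigma_e>0$ independently with probability $1-e^{-2|K_e|}$.

The following is known. See \cite[Chapter 3]{New97}, and see \cite[Theorem 4.2]{Lupu}, where it is credited to M.~Lis, for the formulation through holonomies.

\begin{prop}\label{twist}
One has $Z^\tau_{D,K}/Z^+_{D,|K|}=\phi^1_{D,|K|}(\mathcal T)$. If $\sigma$ has law $\mu^\tau_{D,K}$, the associated FK configuration $\omega$ has law $\phi^1_{D,|K|}(\,\cdot\mid\mathcal T)$. Given $\omega$, the law of $\sigma$ is invariant under flipping a cluster that does not contain $\partial$.
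\end{prop}

\begin{proof}
Expand the product of the factors $e^{K_e\sigma_e}=e^{-|K_e|}(1+(e^{2|K_e|}-1)\mathbf 1_{K_e\sigma_e>0})$. The number of $\sigma$ with $K_e\sigma_e>0$ on all of $\omega$ is $2^{k(\omega)-1}\mathbf 1_{\mathcal T}(\omega)$.
\end{proof}

The event $\mathcal T$ is decreasing, so the FKG inequality gives the next statement.

\begin{cor}\label{dom}
If $|K|\le\beta$, then $\omega$ is stochastically dominated by $\phi^1_{D,\beta}$. In particular, $|\mu^\tau_{D,K}[\sigma_x]|\le\mu^+_{D,\beta}[\sigma_x]$ and $|\mu^\tau_{D,K}[\sigma_e]|\le\mu^+_{D,\beta}[\sigma_e]$.
\end{cor}

\subsection{The pure planar model near criticality}

Let $m_r(b)=\mu^+_{\La_r,b}[\sigma_0]$. In this subsection $d=2$, and $u_c=1/\sqrt2$ is the expectation of $\sigma_e$ at $\beta_c$. We use four known facts, in which $\delta,\rho>0$ are small.

\smallskip\noindent\textbf{(F1)} If $b\le\beta_c-\delta$, then, whatever the configuration outside $\La_{r+2}$, an open path joins $0$ to distance $r\ge1$ with probability at most $Cre^{-c\delta r}$. The same holds for dual paths if $b\ge\beta_c+\delta$. This follows from the exact correlation length, which is of order $1/\delta$ at $\beta_c-\delta$ \cite{BDC}, from the Simon--Lieb inequality, and from duality.

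\smallskip\noindent\textbf{(F2)} If $|b-\beta_c|\le\rho$ and $e\ni0$, the expectation of $\sigma_e$ in $\La_r$, with plus or free boundary condition, is within $C(1/r+\rho\log(1/\rho))$ of $u_c$. Indeed, these two expectations bracket the infinite-volume one, which is $u_c+O(\rho\log(1/\rho))$ \cite{Ons}. Their difference is $O(1/r)$ at $\beta_c$ \cite{HS}. It keeps this order up to the correlation length \cite[Theorems 1.3 and 1.6(iii)]{DM}, and it decreases with $r$.

\smallskip\noindent\textbf{(F3)} If $|b-\beta_c|\le\rho$ and $10\le r\le c/\rho$, then under the wired measure on $\La_r\setminus\La_{r/2}$, with probability at least $c$, no open path joins $\La_{r/2}$ to $\La_r^c$ \cite[Theorem 2.1]{DM}.

\smallskip\noindent\textbf{(F4)} For events $A$ depending on the edges inside $\La_r$, one has $\phi^\xi_{\La_{2r},\beta_c}(A)\le C\phi_{\beta_c}(A)$ for all $\xi$ \cite{DHN}. Let $\pi(r,R)$ be the critical four-arm probability, that is, the probability that two distinct clusters of $\La_R\setminus\La_r$ cross this annulus. Let $\pi(R)=\pi(10,R)$. For $20\le r\le R/2$ one has $\pi(r,2r)\ge c$ and $\pi(r,R)\asymp\pi(R)/\pi(r)$ \cite[Theorem 1.3]{CDH}. Finally, $\pi(R)=R^{-35/24+o(1)}$ \cite{Wu}.

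\smallskip
We will coarse-grain at the scale $L(\delta)=\lceil\delta^{-1}\log^2\delta\rceil$.

\begin{lemma}\label{mag}
Let $L=L(\delta)$. As $\delta\to0$, $m_L(b)/m^*(b)\to1$ uniformly in $b\ge\beta_c+\delta$. For $b\le\beta_c+\delta$ and $r\le L$, one has $m_r(b)\le C(r+1)^{-1/8}\log L$.
\end{lemma}

\begin{proof}
Let $b\ge\beta_c+\delta$. Let $A$ be the event that $\La_L\setminus\La_{L/2}$ contains an open circuit around $0$, and that the outermost one is connected to infinity. Conditioning on this circuit gives $m_L(b)\ge m^*(b)\ge\phi_b(A)m_L(b)$. If $A$ fails, a dual path of diameter at least $|y|/2$ starts from some $y$ with $|y|\ge L/3$. By (F1), this has probability at most $\sum_{k\ge L/3}Ck^2e^{-c\delta k}=o(1)$.

For the second claim we may assume $r$ large. Choose $\delta'\ge\delta$ with $L(\delta')=r$. Then $m_r(b)\le m_r(\beta_c+\delta')\le2m^*(\beta_c+\delta')\le C\delta'^{1/8}$, and $\delta'\le Cr^{-1}\log^2r$.
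\end{proof}

\section{The disorder-averaged Gibbs measure}\label{S3}

\subsection{Definition and statement of the key estimate}

Let $E=E(\La_n)$, and let $N=\{e\in E:J_e=a\}$ be the set of impurities. Put
\[
b=\beta-\lambda p\quad\text{if }d=2,\qquad b=\beta\quad\text{if }d\ge3.
\]
We use two reference measures $\mu$. In \emph{case I}, $\mu=\mu_b^+$. In \emph{case II}, $\mu=\mu^\tau_{\La_n,b}$ with $\tau$ deterministic. Let $\av\cdot_N$ be the probability measure proportional to $\exp(\sum_{e\in E}(\beta J_e-b)\sigma_e)\,\mu$, and let
\[
\nu_n=\E\av\cdot_N .
\]
In case II, $\av\cdot_N=\mu^\tau_{\La_n,\beta J}$. In case I, it is a mixture of such measures over $\tau$.

\begin{lemma}\label{press}
In both cases, $m(\beta,p)\ge\limsup_n\nu_n[M_{\La_n}]/|\La_n|$. Conversely, suppose that for some $r$ and $\bar m\ge0$ one has $\nu_n[\sigma_x\mid\sigma\text{ outside }\La_r(x)]\le\bar m$ whenever $\La_r(x)\subset\La_n$. Then $m(\beta,p)\le\bar m$.
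\end{lemma}

\begin{proof}
Boundary conditions change $\av{e^{hM_{\La_n}}}_N$ by a factor $e^{O(n^{d-1})}$, so $\psi$ can be computed with $\av\cdot_N$. For $h>0$, Jensen's inequality gives
\[
h\,\nu_n[M_{\La_n}]\le\E\log\av{e^{hM_{\La_n}}}_N\le\log\nu_n[e^{hM_{\La_n}}].
\]
The first claim follows. For the second, tile $\La_n$, up to a boundary layer, by cubes $B$ of side $R$. Given the spins outside $B$, the mean of $M_B$ is at most $(\bar m+Cr/R)R^d$. Hoeffding's lemma and successive conditioning give $\psi(h)\le h(\bar m+Cr/R)+h^2R^d$. Divide by $h$, let $h\to0$, and then let $R\to\infty$.
\end{proof}

By Corollary \ref{dom} one can always take $\bar m=m_r(\beta)$. Hence
\begin{equation}\label{upper}
m(\beta,p)\le m^*(\beta).
\end{equation}

A function $f:\{-1,1\}^E\to\mathbb R$ is \emph{$\eta$-Lipschitz at $e$} if changing the coordinate $e$ changes $f$ by at most $\eta$. It is \emph{$\eta$-Lipschitz} if this holds at every edge. We view $f$ as a function of the spins through $(\sigma_e)_{e\in E}$.

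\begin{prop}\label{key}
There is $f:\{-1,1\}^E\to\mathbb R$ such that $\nu_n\propto e^f\mu$ and the following holds.
\begin{enumerate}
\item If $\beta\le\beta_1$ and $p\le1/2$, then $f$ is $Cp$-Lipschitz. Given $\sigma$, the set $N$ is dominated by Bernoulli percolation of density $Cp$. Here $C$ depends on $\beta_1$.
\item Let $d=2$, and let $\rho=p+|\beta-\beta_c|$ be small. Put $\bar\rho=\rho\log(1/\rho)$ and $\ell=\lfloor1/\bar\rho\rfloor$. Then $f$ is $Cp\bar\rho$-Lipschitz at every edge in case I, and at every edge at distance more than $3\ell$ from $\La_n^c$ in case II.
\end{enumerate}
\end{prop}

\subsection{The energy under arbitrary boundary conditions}

A boundary condition of mixed signs may give a smaller expectation of $\sigma_e$ than the free one. We first show that it cannot be much smaller.

\begin{lemma}\label{energy}
Let $d=2$, let $\rho$ be small, and assume $|K_g-\beta_c|\le\rho$ for all edges $g$. For $1\le r\le c/\rho$, $e\ni0$ and any $\tau$,
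\[
\mu^\tau_{\La_r,K}[\sigma_e]\ge u_c-C\big(1/r+\rho\log(1/\rho)\big).
\]
\end{lemma}

\begin{proof}
We may assume $r\ge10$. Let $B=\La_{r/2}$. Let $Z(\zeta,\tau)$ be the partition function of $\La_r\setminus B$ with spins $\zeta$ on $B$ and $\tau$ on $\La_r^c$. If $\zeta\ge\zeta'$, then $Z(\zeta,\tau)/Z(\zeta',\tau)$ is the expectation of an increasing function, so it increases with $\tau$. Therefore
\[
X(\zeta,\tau)=\frac{Z(\zeta,\tau)Z(-,-)}{Z(\zeta,-)Z(-,\tau)}
\]
increases in each argument, and $1\le X\le X(+,+)=(Z(+,+)/Z(+,-))^2$. By Proposition \ref{twist}, $Z(+,-)/Z(+,+)$ is the wired probability that the annulus is not crossed. By (F3) and monotonicity in $K$, we get $X\le C$. Thus
\[
Z(\zeta,\tau)Z(\zeta',\tau')\le C^2Z(\zeta,\tau')Z(\zeta',\tau).
\]
The probability of $\{\sigma|_B=\zeta\}$ under $\mu^\tau_{\La_r,K}$ is proportional to $Z(\zeta,\tau)$ times a function of $\zeta$ alone. Summing over $\zeta'$, we obtain for all $\tau,\tau'$
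\begin{equation}\label{ratio}
\mu^\tau_{\La_r,K}(\sigma|_B=\zeta)\le C^2\mu^{\tau'}_{\La_r,K}(\sigma|_B=\zeta).
\end{equation}

Let $B'=\La_{r/2-1}$ and $\Delta(\sigma)=\mu^+_{B',K}[\sigma_e]-\mu^\sigma_{B',K}[\sigma_e]$. This is a function of $\sigma|_B$, and it is non-negative by Corollary \ref{dom}. The free Ising measure $\mu^{\rm f}$ on the edges $E(\La_r)$ is a mixture of the $\mu^{\tau'}_{\La_r,K}$. So \eqref{ratio} gives
\[
\mu^+_{B',K}[\sigma_e]-\mu^\tau_{\La_r,K}[\sigma_e]=\mu^\tau_{\La_r,K}[\Delta]\le C^2\mu^{\rm f}[\Delta]=C^2\big(\mu^+_{B',K}[\sigma_e]-\mu^{\rm f}[\sigma_e]\big).
\]
We conclude by Griffiths' inequality and (F2).
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $t=\tanh((1-a)\beta)$ and $v=p/(1-p)$. Up to a constant, an impurity at $e$ multiplies the Boltzmann weight by $1-t\sigma_e$. For $s\in\{-1,1\}^E$, set
\[
Z(N)=\Big\langle\prod_{e\in N}(1-t\sigma_e)\Big\rangle_{\emptyset},\qquad G(s)=\sum_{N\subset E}\frac1{Z(N)}\prod_{e\in N}v(1-ts_e).
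\]
Let $Q_s$ be the probability measure on $N$ proportional to the terms of this sum. Then $\nu_n\propto e^f\mu$ with
\[
f(s)=\log G(s)+(\beta-b)\sum_{e\in E}s_e,
\]
and $Q_{(\sigma_e)}$ is the conditional law of $N$ given $\sigma$.

For $e\notin N$ we have $Z(N\cup\{e\})=Z(N)(1-t\av{\sigma_e}_N)$. So under $Q_s$ the odds of $\{e\in N\}$, given the rest of $N$, are at most $v(1+t)/(1-t)$. This proves the domination in (1). Splitting $G$ according to whether $e\in N$ gives
\begin{equation}\label{diff}
f|_{s_e=1}-f|_{s_e=-1}=\log\frac{1+v(1-t)A_e}{1+v(1+t)A_e}+2(\beta-b),\qquad A_e=Q_s\Big[\frac1{1-t\av{\sigma_e}_N}\,\Big|\,e\notin N\Big].
\end{equation}
Note that $A_e$ does not depend on $s_e$. Since $0\le A_e\le1/(1-t)$, part (1) follows.

For (2), it suffices to prove that
\begin{equation}\label{goal}
Q_s\big[\,|\av{\sigma_e}_N-u_c|\ \big|\ e\notin N\big]\le C\bar\rho .
\end{equation}
Indeed, \eqref{goal} gives $tA_e=t/(1-tu_c)+O(\bar\rho)=\lambda+O(\bar\rho)$. Then \eqref{diff} equals $-2ptA_e+2\lambda p+O(p^2)=O(p\bar\rho)$.

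Let $B$ be the box of radius $\ell$ around an endpoint of $e$, and let $F=(E\cap E(B))\setminus\{e\}$. We condition further on $N\setminus F=N_0$, where $e\notin N_0$, and write $I=N\cap F$. Let $u^+$ be the expectation of an edge variable at the origin under $\mu^+_{\La_\ell,\beta}$. By (F2), $|u^+-u_c|\le C\bar\rho$. By Corollary \ref{dom}, applied in a box of radius $\ell$,
\begin{equation}\label{oneside}
\av{\sigma_g}_N\le u^+\qquad\text{for every $N$ and every }g\in F\cup\{e\}.
\end{equation}
This one-sided bound will allow us to use first moments only. Put $\gamma=t/(1-tu^+)$ and
\[
Y_g=\frac{1-t\sigma_g}{1-tu^+}=1+\gamma(u^+-\sigma_g),\qquad W(I)=\Big\langle\prod_{g\in I}Y_g\Big\rangle_{N_0},\qquad \Delta(I)=u^+-\av{\sigma_e}_{N_0\cup I}.
\]
By \eqref{oneside}, $\Delta\ge0$. For $g\notin I$, it also gives $W(I\cup\{g\})=W(I)\av{Y_g}_{N_0\cup I}\ge W(I)$. Hence $W\ge1$.

The conditional law of $I$ is proportional to $\mathbf R(I)/W(I)$, where $\mathbf R$ is the product measure with odds $v(1-ts_g)/(1-tu^+)$. Its marginals $r_g$ are at most $Cp$. Using $1/W\le W$ and Jensen's inequality, the conditional mean of $\Delta$ is
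\begin{equation}\label{firstmoment}
\frac{\mathbf R[\Delta/W]}{\mathbf R[1/W]}\le\mathbf R[\Delta W]\,\mathbf R[W].
\end{equation}
Both factors on the right are annealed quantities. With $\Pi=\prod_{g\in F}(1+r_g\gamma(u^+-\sigma_g))$,
\[
\mathbf R[W]=\av\Pi_{N_0},\qquad\mathbf R[\Delta W]=\av{(u^+-\sigma_e)\Pi}_{N_0}.
\]

Reweighting $\av\cdot_{N_0}$ by $\Pi$ lowers the couplings on $F$ by $O(p)$. The resulting couplings on $E(B)$ are within $C\rho$ of $\beta_c$. We condition on the spins outside $B$ and apply Lemma \ref{energy}, with $C\rho$ in place of $\rho$. This gives
\[
\mathbf R[\Delta W]\le C\bar\rho\,\mathbf R[W].
\]
It remains to bound $\mathbf R[W]$. We have $\Pi\le e^U$ with $U=\sum_gr_g\gamma(u^+-\sigma_g)$. For $\theta\in[0,1]$, let $\av\cdot^\theta$ be $\av\cdot_{N_0}$ reweighted by $e^{\theta U}$. Its couplings on $E(B)$ are again within $C\rho$ of $\beta_c$. Apply Lemma \ref{energy} around each $g\in F$, in the largest box that fits in $B$:
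\[
\log\mathbf R[W]\le\int_0^1\av U^\theta d\theta\le Cp\sum_{g\in F}\Big(\frac1{1+\operatorname{dist}(g,B^c)}+\bar\rho\Big)\le Cp\,\ell\log\ell\le C.
\]
So \eqref{firstmoment} is at most $C\bar\rho$, uniformly in $N_0$ and $s$. This proves \eqref{goal}. \qed

\section{Local effect of a Lipschitz weight}\label{S4}

In this section $d\ge2$, and all couplings equal $b>0$. Fix an integer $L\ge2$. The \emph{blocks} are the sets $B_z=Lz+\{0,\dots,L-1\}^d$, $z\in\Z^d$. For $\eta\ge0$, define
\[
\chi=\sum_{|y|\le4L}\mu_b^+[\sigma_0\sigma_y],\qquad\Theta=\eta\big(\mu^+_{B_0,b}[M_{B_0}]+L^{d-1}\big)+\eta^2L^d\chi .
\]
We use the inequality of Ding, Song and Sun \cite[Corollary 1.3]{DSS}. Under any boundary condition and any external field, the covariance of $\sigma_x$ and $\sigma_y$ is at most the free two-point function in zero field, and hence at most $\mu_b^+[\sigma_x\sigma_y]$.

Let $f$ be $\eta$-Lipschitz at the edges of $E(D)$, and put $h=d\eta$. Flipping a spin of $D$ changes $f$ by at most $2h$. So the functions $hM_D\pm f$ are increasing in $\sigma|_D$. This way of applying FKG to non-monotone functions goes back to Newman \cite{New83}.

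\begin{lemma}\label{one}
If $x\in D\subset\La_{4L}(x)$, then reweighting $\mu^\tau_{D,b}$ by $e^f$ changes the mean of $\sigma_x$ by at most $d\eta\chi$.
\end{lemma}

\begin{proof}
By FKG, the reweighted measure lies stochastically between the measures with external fields $-h$ and $h$. The derivative of the mean of $\sigma_x$ in the field is at most $\chi$.
\end{proof}

\begin{lemma}\label{cs}
Let $D$ be a union of $k$ blocks. Let $P$ be a mixture of measures $\mu^\tau_{D,b}$ under which $(\sigma_e)_{e\notin E(D)}$ is deterministic, and let $\bar P\propto e^fP$. Then for every event $A$,
\[
\bar P(A)\le e^{Ck\Theta}P(A)^{1/2}.
\]
The event may involve extra variables whose law given $\sigma$ is the same under $P$ and $\bar P$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, it suffices to show that $P[e^{2f}]\le e^{Ck\Theta}P[e^f]^2$. Let $H$ be obtained from $f$ by setting to $1$ the variables of the edges between $D$ and $D^c$. Then $|f-H|\le Ck\eta L^{d-1}$, so we may replace $f$ by $H$. Now $H$ is a function of $\sigma|_D$, the same for all $\tau$ in the mixture, and $hM\pm H$ are increasing. We omit the indices $D$ and $b$.

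Let $\Psi(\theta)=\mu^+[e^{\theta M}]$ for $\theta\ge0$. By monotonicity in the boundary condition and the covariance bound,
\[
\Psi(\theta)\le\mu^+_{B_0,b}[e^{\theta M_{B_0}}]^k\le\exp\big(k\theta\,\mu^+_{B_0,b}[M_{B_0}]+k\theta^2L^d\chi\big).
\]
By monotonicity, FKG and Jensen's inequality,
\[
\mu^\tau[e^{4(hM+H)}]\le\mu^+[e^{4(hM+H)}]\le\frac{\Psi(8h)}{\mu^+[e^{4(hM-H)}]}\le\Psi(8h)\,e^{4\mu^+[H]}.
\]
Also $\mu^\tau[e^{-4hM}]\le\Psi(4h)$. So Cauchy--Schwarz gives $\mu^\tau[e^{2H}]\le e^{2\mu^+[H]+Ck\Theta}$.

In the other direction, $\mu^\tau[hM-H]\le\mu^+[hM-H]$ gives $\mu^\tau[H]\ge\mu^+[H]-2h\mu^+[M]$. Hence $\mu^\tau[e^H]\ge e^{\mu^+[H]-Ck\Theta}$. Both bounds are uniform in $\tau$, so they pass to $P$.
\end{proof}

\begin{lemma}\label{scales}
Let $d=2$, $b=\beta-\lambda p$ and $\delta=|b-\beta_c|$, and assume $\delta\ge p^\alpha$. Take $L=L(\delta)$, and let $\eta=Cp\bar\rho$ be the constant in Proposition \ref{key}(2). As $\delta\to0$, uniformly in such $p$, one has $\rho\to0$, $\ell\le L$, $\Theta\to0$ and $\eta\chi=o(\delta^{1/8})$.
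\end{lemma}

\begin{proof}
We have $c\delta\le\rho\le C\delta^{1/\alpha}$. So $\ell\le L$ and $\eta\le C\delta^{2/\alpha}\log(1/\delta)$. Lemma \ref{mag} gives $\mu^+_{B_0,b}[M_{B_0}]\le CL^{15/8}\log L$. Since $\mu^+_b[\sigma_0\sigma_y]\le m_{\lfloor|y|/5\rfloor}(b)^2$ for $|y|\ge5$, it also gives $\chi\le CL^{7/4}\log^2L$. The claims follow from $2/\alpha>15/8$.
\end{proof}

\section{The ordered phase}\label{S5}

\subsection{A coarse-grained Peierls argument}

Let $P$ be the joint law of $\sigma\sim\mu^+_b$ and the associated FK configuration $\omega$. Under $P$, the law of $\omega$ is $\phi_b$, and infinite clusters have spin $+$ \cite{Gri}. Let $f$ be an $\eta$-Lipschitz function of finitely many edge variables, and let $\bar P\propto e^fP$. The measures $P$ and $\bar P$ are equivalent.

A \emph{crossing} of a site $z\in\Z^d$ is an open path in $\La_{8L}(Lz)$ from $\La_{2L}(Lz)$ to the complement of $\La_{4L}(Lz)$. Let $\mathcal G$ be an event, depending on the edges inside $\La_{8L}$, which implies that
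\begin{enumerate}
\item[(G1)] an open path joins $\La_L$ to the boundary of $\La_{8L}$;
\item[(G2)] all crossings of $0$ are connected inside $\La_{8L}$.
\end{enumerate}
A site $z$ is \emph{good} if the translate of $\mathcal G$ by $Lz$ occurs, and \emph{bad} otherwise. The \emph{label} of a good site is the common spin of its crossings. If $z,z'$ are good and $|z-z'|=1$, the path given by (G1) for $z'$ contains a crossing of each. So their crossings are connected and their labels agree. Let $q=\sup_\xi\phi^\xi_{\La_{10L},b}(\mathcal G^c)$.

\begin{prop}\label{peierls}
For every $\varepsilon>0$ there is $q_0=q_0(\varepsilon,d)>0$ such that if $q\le q_0$ and $\Theta\le1$, then $\bar P(0\text{ is good with label }+)\ge1-\varepsilon$.
\end{prop}

\begin{proof}
Join two sites if their distance is at most $21$, and call \emph{contours} the resulting components of bad sites. For a finite set $\Gamma$ of sites, let $E_0=\bigcup_{z\in\Gamma}E(\La_{10L}(Lz))$. One can pick at least $|\Gamma|/41^d$ sites of $\Gamma$ at mutual distances larger than $20$. So under the FK measure on $E_0$, with any boundary condition,
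\begin{equation}\label{allbad}
\text{all sites of $\Gamma$ are bad with probability at most }q^{|\Gamma|/41^d}.
\end{equation}
In particular, for $q$ small, all contours are finite $P$-a.s., and hence $\bar P$-a.s. We fix a finite set $\Gamma$, connected in the above sense, and bound the probability that it is a contour.

\emph{Step 1: geometry.} Let $\Gamma_k$ be the set of sites within distance $k$ of $\Gamma$, and let $V_k=\bigcup_{z\in\Gamma_k}B_z$. Put $D=V_{30}$ and $S=\Gamma_{21}\setminus\Gamma_{20}$. The edges of $E_0$ have their endpoints in $V_{11}$. Whether a site of $S$ is good depends only on edges of $E(D)\setminus E_0$. If $\Gamma$ is a contour, then the event
\[
\mathcal E=\{\text{all sites of $\Gamma$ are bad and all sites of $S$ are good}\}
\]
occurs.

Let $W_0,W_1,\dots$ be the nearest-neighbor components of $\Z^d\setminus\Gamma_{20}$, where $W_0$ is the infinite one. We say that a vertex of $B_z$ lies \emph{over} $z$. Since $\Gamma_{20}$ is connected, each $S\cap W_i$ is connected for the adjacency $|z-z'|=1$ \cite{Tim}. So if all sites of $S$ are good, the sites of $S\cap W_i$ share a label $\varsigma_i$. In that case,
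\begin{equation}\label{label}
\text{an open path from a vertex of $D^c$ over $W_i$ to $V_{20}$ has spin $\varsigma_i$.}
\end{equation}
Indeed, such a path visits a block $B_z$ with $z\in S\cap W_i$, and it starts outside $\La_{8L}(Lz)$. So it contains a crossing of $z$.

\emph{Step 2: conditioning.} Two configurations on $D^c$ are called equivalent if one is obtained from the other by flipping all the spins over some of the $W_i$, $i\ge1$. Let $P_O$ and $\bar P_O$ be our measures conditioned on the class $O$ of $\sigma|_{D^c}$. No edge joins vertices over different $W_i$. So the variables $\sigma_e$, $e\notin E(D)$, are determined by $O$. Therefore, under $P_O$, the spins have weight $\exp(b\sum_{e\in E(D)}\sigma_e)$ on $\{\sigma:\sigma|_{D^c}\in O\}$, and Lemma \ref{cs} applies to $P_O$.

\emph{Step 3: absence of frustration.} Under $P_O$, condition on $\omega$ in $E(D)\setminus E_0$, and assume that all sites of $S$ are good. We claim that the law of $\omega$ on $E_0$ is then an ordinary FK measure. In other words, the topological conditioning of Proposition \ref{twist} is void.

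Let $\mathbb G$ be the graph of the revealed open edges, with vertex set $D$ together with one vertex $\partial_i$ for all the vertices of $D^c$ over $W_i$. Let $\Sigma$ be the set of spin configurations compatible with $O$ and with these edges. Its elements are obtained from any one of them by flipping components of $\mathbb G$ that do not contain $\partial_0$.

Take $\sigma\in\Sigma$ and a simple path of $\mathbb G$ between $x,y\in V_{11}$. The vertices $\partial_i$ cut it into open paths of $\Z^d$. Each piece meets $V_{20}$, because it either ends at $x$ or $y$, or joins vertices over two different $W_i$. By \eqref{label}, the two pieces that end at $\partial_i$ both have spin $\varsigma_i$. Hence $\sigma_x=\sigma_y$. After flipping components, we find an element of $\Sigma$ that is constant on $V_{11}$.

This element is compatible with every $\omega_0\subset E_0$. So the number of elements of $\Sigma$ compatible with $\omega_0$ is $2^{k(\mathbb G\cup\omega_0)-1}$, which proves the claim. By \eqref{allbad}, $P_O(\mathcal E)\le q^{|\Gamma|/41^d}$.

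\emph{Step 4: conclusion.} The set $D$ has at most $61^d|\Gamma|$ blocks. By Lemma \ref{cs}, after averaging over $O$,
\[
\bar P(\Gamma\text{ is a contour})\le\big(e^{C}q^{1/(2\cdot41^d)}\big)^{|\Gamma|}.
\]
If $0$ belongs to an infinite nearest-neighbor component of good sites, its crossings belong to an infinite cluster, and its label is $+$. Otherwise a contour $\Gamma$ contains or surrounds $0$ \cite{Tim}, and then $\Gamma\subset\La_{21|\Gamma|}$. There are at most $C^k$ such sets of size $k$. Summing over $k$ finishes the proof.
\end{proof}

The hypotheses on $f$ are translation invariant. So the proposition also applies with the origin moved to any vertex.

\subsection{Proof of Theorem \ref{T1}(1)}

Fix $\varepsilon>0$, and use case I, so that $\nu_n$ is the spin marginal of $\bar P$. Let $\mathcal G$ be the event that $\La_{8L}$ contains no dual path of diameter at least $L$. It implies (G1), and it implies that an open circuit in $\La_{4L}\setminus\La_{2L}$ surrounds $\La_{2L}$, whence (G2). By (F1), $q\le CL^3e^{-c\delta L}$ if $b\ge\beta_c+\delta$.

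Suppose that $q\le q_0$ and $\Theta\le1$. By Proposition \ref{peierls}, with $\nu_n$-probability at least $1-\varepsilon$, a circuit of $+$ spins in $\La_{4L}\setminus\La_{2L}$ surrounds $0$. On this event, condition on the outermost such circuit and on the spins outside it. By Lemma \ref{one}, the conditional mean of $\sigma_0$ is at least $m^*(b)-2\eta\chi$. On the complementary event, condition on the spins outside $\La_{2L}$. The conditional mean is then at least $-m_L(b)-2\eta\chi$.

The same holds at every vertex $x$. Lemma \ref{one} also bounds the mean of $\sigma_x$, given the spins outside $\La_L(x)$, by $m_L(b)+2\eta\chi$. By Lemma \ref{press},
\begin{equation}\label{sandwich}
(1-\varepsilon)m^*(b)-\varepsilon m_L(b)-2\eta\chi\le m(\beta,p)\le m_L(b)+2\eta\chi .
\end{equation}
Let $\delta=b-\beta_c\ge p^\alpha$. We show that $|m(\beta,p)/m^*(b)-1|\le C\varepsilon$ for $p$ small, in three ranges.

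\emph{Range $\delta\le\delta_0$.} Take $L=L(\delta)$, and take $\eta$ from Proposition \ref{key}(2). If $\delta_0=\delta_0(\varepsilon)$ is small, Lemmas \ref{mag} and \ref{scales} give
\[
q\le q_0,\qquad\Theta\le1,\qquad m_L(b)\le(1+\varepsilon)m^*(b),\qquad\eta\chi\le\varepsilon m^*(b).
\]
So \eqref{sandwich} gives the claim.

\emph{Range $\beta\ge\beta_1$.} Here we use case II with $\tau\equiv+$, and the usual Peierls argument. Given $J$, a dual circuit is a spin interface with probability at most $\min(1,e^{-2\beta\sum J_e})\le e^{-\beta_1\sum J_e}$, where the sum is over the edges that it crosses. Thus
\[
\nu_n(\sigma_x=-1)\le\sum_{k\ge4}k3^k(e^{-\beta_1}+pe^{\beta_1})^k .
\]
Choose $\beta_1=\beta_1(\varepsilon)$ large, and then $p$ small. Both $m(\beta,p)$ and $m^*(b)$ then lie in $[1-\varepsilon,1]$.

\emph{Range $\delta\ge\delta_0$, $\beta\le\beta_1$.} Take the fixed scale $L=L(\delta_0)$, and $\eta=Cp$ from Proposition \ref{key}(1). The bounds on $q$ and $m_L(b)$ from the first range still hold. Moreover, $\Theta$ and $\eta\chi$ tend to $0$ with $p$, uniformly in this range. So \eqref{sandwich} applies again. \qed

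\subsection{Proof of Theorem \ref{T2}}

Here $b=\beta$ and $\eta=Cp$, and we use case I. Let $\mathcal G$ be the event that (G1) and (G2) hold. For $\beta>\beta_c$ one has $q\to0$ as $L\to\infty$. This is Pisztora's coarse graining \cite{Pis}, which holds up to $\beta_c$ by Bodineau's theorem \cite{Bod05}. Fix $\varepsilon>0$, and fix $L$ with $q\le q_0$. Then $\Theta\le1$ for $p$ small.

Let $p_j\to0$. By Lemma \ref{press}, we can choose $n_j\to\infty$ with $\nu_{n_j}[M_{\La_{n_j}}]/|\La_{n_j}|\le m(\beta,p_j)+1/j$. Average $\nu_{n_j}$ over the translations by $\La_{n_j}$, and let $\nu$ be any subsequential limit. It is translation invariant. It is a Gibbs measure of the pure model, because $\eta\to0$. By \cite{Bod06}, all such measures have the form $\nu=\theta\mu^+_\beta+(1-\theta)\mu^-_\beta$.

Given $\sigma$, the probability that $0$ is good with label $+$ is a local function of $\sigma$. By Proposition \ref{peierls}, its mean is at least $1-\varepsilon$ under $\nu$. By the same proposition with $f=0$, and by spin-flip symmetry, its mean is at most $\varepsilon$ under $\mu^-_\beta$. Hence $\theta\ge1-2\varepsilon$, and $\liminf_jm(\beta,p_j)\ge(1-4\varepsilon)m^*(\beta)$. Together with \eqref{upper}, this proves the theorem. \qed

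\section{The disordered phase}\label{S6}

In this section $d=2$. We will bound the FK configuration of the disordered model by a subcritical one, plus an independent sprinkling of density $O(p)$. This density may be much larger than the distance $\delta$ to criticality. The sprinkling is nevertheless harmless, because the four-arm exponent $35/24$ is larger than $1$. The argument is in the spirit of the stability estimates of Garban, Pete and Schramm \cite{GPS}.

\subsection{Sprinkling of the FK configuration}

Let $\omega$ be an edge configuration and $Q$ a box. A set $F$ of edges inside $Q$ is \emph{essential in $Q$} if, for every $g\in F$, the endpoints of $g$ lie in two distinct clusters of $(\omega\cup F)\setminus\{g\}$ restricted to $Q$, and both clusters reach the boundary of $Q$. If $Q'\subset Q$ is a smaller box, then the edges of $F$ inside $Q'$ form an essential set in $Q'$.

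Let $S$ be a Bernoulli percolation independent of $\omega$. Let $\mathcal A_r(x)$ be the event that some $F\subset S$ is essential in $\La_{3r}(x)$ and contains an edge with an endpoint in $\La_r(x)$.

\begin{lemma}\label{ess}
Let $\omega\sim\phi_{\beta_c}$, and let $S$ have density $p'$. There is an integer $K$ such that, for $p'$ small and all $r=20K^j\le1/p'$, the probability $w(r)$ of $\mathcal A_r(0)$ is at most $Cp'r^{3/5}$.
\end{lemma}

\begin{proof}
Let $K\ge100$ and $R=Kr$. Suppose that $\mathcal A_R(0)$ occurs, with an essential set $F$. Some $g\in F$ has an endpoint in $\La_r(x)$, for some $x\in r\Z^2\cap\La_R$. Then $\mathcal A_r(x)$ occurs. Consider the annulus $\La_R(x)\setminus\La_{12r}(x)$. If an edge of $F$ has an endpoint in it, then $\mathcal A_r(y)$ occurs for some $y\in r\Z^2\cap\La_{3R}$ with $|y-x|>11r$. If not, the two clusters of the endpoints of $g$ cross the annulus using only edges of $\omega$, and they are not connected in it. By (F4),
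\[
w(Kr)\le C_1K^2\frac{\pi(Kr)}{\pi(r)}\,w(r)+C_1K^4w(r)^2,
\]
where $C_1$ does not depend on $K$.

Fix $K$ with $2C_1\le K^{1/100}$. The ratio $\pi(Kr)/\pi(r)$ is bounded below uniformly in $r$. So the second term is at most the first as long as $w(r)\le c$. Also $w(20)\le Cp'$. For $r=20K^j$, as long as $w\le c$ at all previous scales, iteration gives
\[
w(r)\le Cp'r^{2+1/100}\pi(r)\le Cp'r^{3/5}.
\]
For $r\le1/p'$ the right side is at most $Cp'^{2/5}\le c$. So the induction continues up to that scale.
\end{proof}

\begin{prop}\label{sprinkle}
Fix $C_0$. Let $p^\alpha\le\delta\le\lambda p$, $b=\beta_c-\delta$ and $L=L(\delta)$. Let $\omega\sim\phi^1_{\La_{10L},b}$, and let $S$ have density $C_0p$. The probability that $\omega\cup S$ joins $\La_L$ to the boundary of $\La_{8L}$ tends to $0$ with $p$, uniformly in $\delta$.
\end{prop}

\begin{proof}
Choose $R=20K^j$ of order $1/(p\log(1/p))$. Then $R=o(L)$.

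We first transfer Lemma \ref{ess} from $\beta_c$ to $b$. Fix a boundary condition $\xi$. Let $\Phi$ be the logarithm of the partition function of $\phi^\xi_{\La_{6R},b'}$, as a function of $y=\log(e^{2b'}-1)$. It is convex, and $\Phi'$ is the mean number of open edges. Let $y_c$ and $y_c-\theta$ correspond to $\beta_c$ and $b$, so that $\theta\le Cp$. The density of $\phi^\xi_{\La_{6R},b}$ with respect to $\phi^\xi_{\La_{6R},\beta_c}$ has second moment
\[
\exp\big(\Phi(y_c)-2\Phi(y_c-\theta)+\Phi(y_c-2\theta)\big)\le\exp\big(\theta(\Phi'(y_c)-\Phi'(y_c-2\theta))\big).
\]
The probability that an edge $e$ is open lies between its free and wired values in the largest box around $e$. These values are $\frac12(1-e^{-2b'})(1+u)$, where $u$ is the corresponding mean of $\sigma_e$. So by (F2), the last exponent is at most $Cp(R\log R+R^2p\log(1/p))\le C$. By Cauchy--Schwarz, (F4) and Lemma \ref{ess}, we get in the setting of the proposition
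\begin{equation}\label{transfer}
\mathbb P(\mathcal A_R(x))\le C(pR^{3/5})^{1/2}\le Cp^{1/5},\qquad x\in\La_{7L}.
\end{equation}

By (F1), with probability tending to $1$, no path of $\omega$ joins $\La_{3L}$ to $\La_{6L}^c$. Suppose this is so, and that $\omega\cup S$ joins $\La_L$ to the boundary of $\La_{8L}$. Take a minimal $F\subset S$ such that $\omega\cup F$ does. A simple path that realizes the connection uses every edge of $F$, and no edge of $F$ can be bypassed. So in every box $Q\subset\La_{7L}\setminus\La_{2L}$, the edges of $F$ inside $Q$ form an essential set.

Moreover, $F$ has an edge with an endpoint of norm between $3L$ and $6L$. Hence $\mathcal A_R(x)$ occurs for some $x\in R\Z^2\cap\La_{7L}$. By \eqref{transfer}, this has probability at most
\[
C(L/R)^2p^{1/5}\le Cp^{1/5-2(\alpha-1)}\log^6(1/p).
\]
This tends to $0$, since $2(\alpha-1)<2/15$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}(2)}

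We use case II. Sample $N$, then $\sigma\sim\av\cdot_N$, and then the FK configuration $\omega^N$ associated with $\sigma$ for the couplings $\beta J$. We will show that for $\La_r(x)\subset\La_n$,
\begin{equation}\label{decay}
\mathbb P\big(\omega^N\text{ joins $x$ to }\La_r(x)^c\ \big|\ \sigma\text{ outside }\La_r(x)\big)\le Ce^{-cr},
\end{equation}
with constants depending on $\beta$ and $p$. This suffices. Indeed, by Proposition \ref{twist}, flipping the cluster of $x$ when it is contained in $\La_r(x)$ preserves the law of $(N,\sigma,\omega^N)$. This gives the bound on correlations. It also shows that Lemma \ref{press} applies with $\bar m=Ce^{-cr}$ for every $r$, so that $m(\beta,p)=0$.

For $\beta<\beta_c$, \eqref{decay} follows from Corollary \ref{dom} and (F1). So assume $\beta\ge\beta_c$. Then $\delta=\beta_c-b\in[p^\alpha,\lambda p]$. Let $L=L(\delta)$.

Let $X$ and $X'$ be Bernoulli percolations of densities $1-e^{-2b}$ and $1-e^{-2\lambda p}$, independent of each other and of $(N,\sigma)$. We can realize $\omega^N$ so that an edge $e\notin N$ is open exactly when $\sigma_e=1$ and $e\in X\cup X'$. Put $\omega=\{e\in X:\sigma_e=1\}$. Then $\omega^N\subset\omega\cup X'\cup N$. By Proposition \ref{key}(1), we can enlarge $X'\cup N$ to a Bernoulli percolation $S$ of density $C_0p$, independent of $(\sigma,X)$. Thus $\omega^N\subset\omega\cup S$.

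Call a site $z$ \emph{crossed} if $\omega\cup S$ joins $\La_L(Lz)$ to the boundary of $\La_{8L}(Lz)$. Let $D_z=\bigcup_{|z'-z|\le10}B_{z'}$, and suppose that $\La_{20L}(Lz)\subset\La_n$. Condition on $\sigma$ outside $D_z$, and on $X$ and $S$ outside $E(D_z)$. The law of the spins is then proportional to $e^f\mu^{\tau'}_{D_z,b}$ for some $\tau'$. Since $\ell\le L$, Proposition \ref{key}(2) holds on $E(D_z)$, and $\Theta\le1$ by Lemma \ref{scales}.

Without the weight $e^f$, Corollary \ref{dom} shows that $\omega$ restricted to $E(\La_{10L}(Lz))$ is dominated by $\phi^1_{\La_{10L}(Lz),b}$. So by Lemma \ref{cs} and Proposition \ref{sprinkle}, the conditional probability that $z$ is crossed is at most some $\varepsilon(p)$, which tends to $0$ with $p$. The conditioning determines whether $z'$ is crossed for all $|z'-z|>20$.

If $\omega\cup S$ joins $x$ to $\La_r(x)^c$, there is a self-avoiding path of $k=\lfloor r/L\rfloor-40$ crossed sites $z$, starting from the site of the block of $x$, all with $\La_{20L}(Lz)\subset\La_r(x)$. Given the spins outside $\La_r(x)$, this has probability at most $4^k\varepsilon(p)^{k/41^2}$. For $p$ small, this proves \eqref{decay}. \qed

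\section{Interpretation and scope of the results}\label{S7}

The constant $\lambda$ is also the initial slope for the annealed model at fixed impurity concentration \cite{TB}. In the notation of Section \ref{S3}, the quenched and annealed models differ locally by the weight $1/W$. Proposition \ref{key} says that this weight does not act at first order in $p$.

In a frustrated model, percolation of FK clusters need not imply order, and the two thresholds are expected to differ for $p>0$. For $p$ small, \eqref{decay} shows that the FK clusters are exponentially small up to $\beta_c+\lambda p-p^\alpha$. So in the plane the two thresholds can only differ at order $o(p)$.

We do not prove that there is a single transition inside the window of width $2p^\alpha$, and we do not expect the exponent $16/15$ to be optimal. In Theorem \ref{T1}(2), the decay of correlations is for boundary conditions that do not depend on $J$, and we do not claim uniqueness of the Gibbs measure. For $d\ge3$ and $a<0$, we do not know whether the critical point moves by $O(p)$.

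\end{document}
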